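\documentclass[11pt]{amsart}

\usepackage{amssymb,amsmath}
\usepackage[margin=1.2in]{geometry}

\newtheorem{thm}{Theorem}
\renewcommand{\thethm}{\Alph{thm}}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{quinn}{Handle Smoothing Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{remark*}{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cs}{\mathbin{\#}}
\newcommand{\cp}{\mathbb{CP}^2}
\newcommand{\cpbar}{\overline{\mathbb{CP}}{}^2}
\newcommand{\id}{\mathrm{id}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\interior}{int}
\DeclareMathOperator{\GL}{GL}

\title{Zero-dimensional corks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
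We show that every homeomorphism between smooth, closed, simply-connected $4$-manifolds is isotopic to one that is a diffeomorphism off a topologically tame Cantor set. This set and its image have Hausdorff dimension at most $2$, and the bound is sharp. For any finite group $G$, every $G$-indexed family of smoothings of such a manifold is obtained by regluing a single Cantor set by the elements of $G$.
\end{abstract}

\maketitle

\setcounter{section}{-1}

\section{Introduction}

In a \emph{cork twist}, a compact contractible piece of a smooth $4$-manifold is cut out and glued back by a diffeomorphism of its boundary. This preserves the homeomorphism type \cite{freedman} but, as Akbulut found \cite{akbulut}, it can change the diffeomorphism type. The cork theorem of Curtis, Freedman, Hsiang and Stong \cite{cfhs} and Matveyev \cite{matveyev} says that all exotic smoothings of closed simply-connected $4$-manifolds arise in this way. Auckly, Kim, Melvin and Ruberman \cite{akmr} constructed corks whose twists are indexed by any finite subgroup of $\mathrm{SO}(4)$. Gompf \cite{gompf} found corks of infinite order, and Melvin and Schwartz \cite{ms} realized every finite list of smoothings by one cork.

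Behind these results is the question of how much of a $4$-manifold has to be altered in order to change its smooth structure. For a homeomorphism $h$ of smooth manifolds, let $\Sing(h)$ be the closed set of points at which $h$ is not a local diffeomorphism. How small can $\Sing(h)$ be made? The cork theorem confines it to a contractible submanifold, and the work of Casson and Freedman confines it to an exotic $\R^4$ (see \cite{df}). Quinn's smoothing theory \cite[\S2.2]{quinn}, \cite[Chapter 8]{fq}, which is the closest precedent for this paper, lowers its dimension to one. On the other hand, if $\Sing(h)$ lies in a disjoint union of smooth balls, then the two manifolds differ only by a homotopy sphere, and so have the same Seiberg--Witten invariants. This might suggest that an effective cork cannot be broken into small separate pieces. We show that it always can.

\begin{thm}\label{T:main}
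Every homeomorphism $X\to X'$ of smooth, closed, simply-connected $4$-manifolds is isotopic to one that restricts to a diffeomorphism
\[
X-K\ \longrightarrow\ X'-K',
\]
where $K$ and $K'$ are topologically tame Cantor sets of Hausdorff dimension at most $2$.
\end{thm}

Since $X$ is the end compactification of $X-K$, it follows that two such manifolds are homeomorphic if and only if they become diffeomorphic when a Cantor set is deleted from each. The topological dimension of $K$ is zero, and its Hausdorff dimension is also the least possible.

\begin{thm}\label{T:sharp}
Let $h\colon X\to X'$ be a homeomorphism of smooth, closed, simply-connected $4$-manifolds. If $\Sing(h)$ has $2$-dimensional Hausdorff measure zero, then $X'$ is diffeomorphic to $X\cs\Sigma$ for a homotopy sphere $\Sigma$.
\end{thm}

The Cantor set can be found inside any given cork.

\begin{cor}\label{C:cork}
Every diffeomorphism between the boundaries of two smooth, compact, contractible $4$-manifolds extends to a homeomorphism that is a diffeomorphism off a tame Cantor set in the interior.
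\end{cor}

One can therefore regard the Cantor set itself as the cork. If $U\subset X$ is an open neighborhood of $K$, and $g$ is a homeomorphism of $(U,K)$ that is a diffeomorphism off $K$, then gluing $U$ to $X-K$ by $g|_{U-K}$ gives a smooth manifold $(X-K)\cup_g U$. The corks of \cite{akmr} have an analogue of this kind, with no restriction on the finite group or on the family of smoothings.

\begin{cor}\label{C:equiv}
Let $G$ be a finite group, and let $X_g$, for $g\in G$, be smooth, closed, simply-connected $4$-manifolds homeomorphic to $X=X_1$. There are a tame Cantor set $K\subset X$, an open neighborhood $U$ of $K$, and an action of $G$ on $(U,K)$, smooth off $K$, such that $(X-K)\cup_g U$ is diffeomorphic to $X_g$ for every $g$.
\end{cor}

Unlike Quinn's results, Theorem~\ref{T:main} cannot be proved by small perturbations: the corresponding approximation statement is false (Proposition~\ref{P:approx}). Our proof instead sweeps across the cork in small steps. At each step the \emph{entire} singular set is moved into a small region, by a homeomorphism that is smooth near that set. The homeomorphism has singularities of its own, but these can be kept ahead of the sweep. In this way a trail of small disjoint pieces is left behind. Repeating the process inside the pieces, alternately in $X$ and in $X'$, produces the Cantor set.

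The use of extra copies of a cork placed in small balls goes back to \cite{matveyev}, and is central in \cite{akmr,ms}. We also use Stallings' method of engulfing with dual skeleta \cite{stallings}. The alternation between source and target is modeled on the proof of Freedman's sphere-to-sphere theorem \cite{freedman}.

\section{Preliminaries and Statement of Results}

This section fixes terminology, records the results that we quote, and develops the general position arguments needed later. Unless stated otherwise, manifolds are smooth, $4$-dimensional and without boundary, and triangulations are smooth. Connected sets are nonempty, and simply-connected sets are connected.

\subsection*{Singular Sets and Cells}

A homeomorphism is \emph{supported in} an open set $U$ if it is the identity outside a compact subset of $U$. To \emph{modify $h$ within $U$} is to replace it by $hg^{-1}$, where $g$ is supported in $U$. Note that
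\begin{equation}\label{E:sing}
\Sing(hg^{-1})\ \subset\ g(\Sing(h))\cup\Sing(g^{-1}),
\qquad
\Sing(h^{-1})=h(\Sing(h)).
\end{equation}
In particular, we are free to move $\Sing(h)$ by any compactly supported diffeomorphism.

A \emph{cell} in $M$ is the image of the closed unit ball under a topological embedding $\R^4\to M$. Its boundary need not be smooth. A Cantor set is \emph{tame} if it is the intersection of a nested sequence of finite disjoint unions of cells, each union lying in the interior of the previous one, with the diameters of the cells tending to zero. Both notions are preserved by homeomorphisms.

\subsection*{Graphs and $2$-Complexes}

A \emph{graph} in $M$ is an embedded finite $1$-complex with smooth edges. By general position, a map of a $2$-complex can be perturbed to miss a graph, so deleting a graph preserves connectivity and simple connectivity. Also, a homotopy of arcs can be replaced by a smooth ambient isotopy. Moving vertices first and then edges gives the following standard fact.

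\smallskip
\noindent$(*)$\ \ {\sl Let $F\subset U\subset M$, with $F$ closed in $M$, $U$ open and simply-connected, and $U-F$ connected. Then any graph in $M$ can be moved off $F$ by a diffeomorphism supported in $U$.}
\smallskip

\noindent For example, a graph in a simply-connected manifold can be moved into any given open ball.

\begin{lemma}\label{L:squeeze}
Let $P$ be a union of closed $4$-simplices of a triangulation of $M$, and let $L\subset M$ be a compact set missing the $2$-skeleton of $P$. There is a graph $J\subset P$ such that, for any open sets $N\supset J$ and $U\supset P$, some diffeomorphism supported in $U$ preserves every simplex and carries $L\cap P$ into $N$.
\end{lemma}

\begin{proof}
Only finitely many $4$-simplices $s\subset P$ meet $L$. In each of them join the barycenter $b_s$ to the barycenters of the five facets, and let $J$ be the union of these segments. The set $N_s=\{x\in s: [b_s,x]\subset N\}$ is open in $s$, is star-shaped about $b_s$, and contains the barycenters of the facets.

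Now $L$ meets each facet in a compact subset of its interior. Contract that subset toward the barycenter of the facet, by a simplex-preserving diffeomorphism supported in a thin neighborhood of the open facet. In this way arrange that $L\cap\partial s\subset N_s$ for each $s$. Then $(L\cap s)-N_s$ is a compact subset of $\interior s$. A radial contraction supported in $\interior s$ carries it into $N_s$, and carries $N_s$ into itself.
\end{proof}

The next lemma says that to avoid a suitable closed set, it is enough to avoid a $2$-complex.

\begin{lemma}\label{L:engulf}
Let $F\subset U_0\subset\overline{U_0}\subset U$, with $F$ closed and $U_0,U$ open in $M$. Suppose that $U_0$ is simply-connected and $U_0-F$ is connected. Then some triangulation of $M$ has a $2$-dimensional subcomplex $Z\subset U$ such that every compact set $L\subset M-Z$ can be moved off $F$ by a diffeomorphism supported in $U$.
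\end{lemma}

\begin{proof}
Triangulate $M$ so finely that the union $P$ of the $4$-simplices meeting $U_0$ lies in $U$, and let $Z$ be the $2$-skeleton of $P$. Given $L$, take $J$ from Lemma~\ref{L:squeeze}. By $(*)$, a diffeomorphism $\chi$ supported in $U_0$ moves $J$ off $F$. The open set $N=\chi^{-1}(M-F)$ contains both $J$ and $M-P$. So the diffeomorphism of Lemma~\ref{L:squeeze} carries all of $L$ into $N$. Follow it by $\chi$.
\end{proof}

\begin{lemma}\label{L:spine}
Let $W$ be an open neighborhood of a cell $B$. Some triangulation of $W$ has a finite $2$-dimensional subcomplex $Y$, null-homotopic in $W$, such that $B$ can be carried into any neighborhood of $Y$ by a diffeomorphism supported in $W$.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{L:engulf} in $W$ with $F=B$, taking $U_0$ and $U$ to be the interiors of two slightly larger concentric cells. Let $Y\subset U$ be the resulting complex. If $N$ is an open neighborhood of $Y$, then a diffeomorphism $\psi$ supported in $U$ moves $\overline U-N$ off $B$. Hence $\psi^{-1}(B)\subset N$.
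\end{proof}

\subsection*{Thin Sets}

We next consider sets that behave like graphs topologically, though not necessarily smoothly.

\begin{definition}
A compact set $S\subset M$ is \emph{thin} if, for each $\eps>0$ and each open $W\supset S$, there is a graph $J\subset W$ with the following property. For every neighborhood $N$ of $J$, some \emph{homeomorphism} $\alpha$ supported in $W$ moves points less than $\eps$ and satisfies $\alpha(S)\subset N$.
\end{definition}

It suffices to consider relatively compact $W$, so the choice of metric is immaterial. Thinness is preserved by smooth open embeddings and by finite disjoint unions. Thin singular sets are supplied by the following theorem of Quinn \cite[\S2.2]{quinn}, \cite[\S8.1]{fq}.

\begin{quinn}
Let $f$ be a homeomorphism from $D^k\times\R^{4-k}$ onto a smooth manifold, where $k\le2$, and suppose that $f$ is a diffeomorphism near the boundary. There are homeomorphisms $\theta$ and $\varphi$, supported in $\interior D^k\times\R^{4-k}$, such that $f\theta$ is a diffeomorphism near $\varphi(D^k\times0)$. If $k\le1$, one can take $\varphi=\id$.
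\end{quinn}

Thus the core of a $2$-handle can be smoothed after it has been moved topologically. The next lemma is in essence also Quinn's; we derive the form that we need.

\begin{lemma}\label{L:thin}
If $\Sing(h)$ is compact and lies in an open set $W$, then $h$ can be modified within $W$ so that its singular set lies in a thin subset of $W$.
\end{lemma}

\begin{proof}
Given $\eps>0$, triangulate $W$ with mesh less than $\eps/10$. For $k=0,1,2$ in turn, consider the finitely many $k$-simplices that meet the current singular set. Their boundaries miss that set. Choose a disk in the interior of each one containing its singular points, and thicken these disks to disjoint handles $D^k\times\R^{4-k}$. Make the handles so thin that they have diameter less than $\eps/5$, meet the $k$-skeleton only in their cores, and have boundaries missing the singular set. Then apply the Handle Smoothing Theorem to each handle.

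This gives homeomorphisms $\theta$ and $\varphi$ supported in $W$, moving points less than $\eps$ and $\eps/5$ respectively, such that $\Sing(h\theta)$ misses the image under $\varphi$ of the $2$-skeleton. Let $H\subset W$ be a compact neighborhood of $\Sing(h\theta)$ that also misses this image. Lemma~\ref{L:squeeze}, applied to $\varphi^{-1}(H)$, gives a graph $J\subset W$ such that $H$ can be carried into any neighborhood of $J$ by a homeomorphism supported in $W$ and moving points less than $\eps$.

Repeat the construction with $h\theta$ and $\interior H$ in place of $h$ and $W$, and so on, obtaining $\theta_n$ and $H_n$ for a sequence $\eps_n\to0$. If each $\eps_{n+1}$ is chosen small enough in terms of the previous choices, the compositions $\theta_1\cdots\theta_n$ and their inverses converge uniformly. The limit is a homeomorphism $\theta_\infty$ supported in $W$. It agrees with $\theta_1\cdots\theta_n$ outside $H_n$, so $\Sing(h\theta_\infty)\subset S=\bigcap H_n$. Every neighborhood of $S$ contains $H_n$ for large $n$, and so $S$ is thin.
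\end{proof}

\begin{lemma}\label{L:props}
Let $S$ be a thin subset of $M$.
\begin{enumerate}
\item[(a)] If $\Omega\subset M$ is open and connected, or open and simply-connected, then so is $\Omega-S$.
\item[(b)] If $M$ is simply-connected, then $S$ lies in the interior of a cell.
\item[(c)] Suppose that $M$ is identified with $\R^4$ by a homeomorphism, and carries the metric of the maximum norm. If $S$ is a finite disjoint union of thin sets of diameter less than $\delta$, then $S$ is covered by the interiors of finitely many disjoint cells of diameter at most $208\delta$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $f\colon(D^k,\partial D^k)\to(\Omega,\Omega-S)$, where $k\le2$. In the definition of thinness, take $W$ to miss $f(\partial D^k)$ and take $\eps$ small. Perturb $f$ rel boundary to miss $J$, and let $N$ be the complement of its image. Then $\alpha^{-1}f$ maps into $\Omega-S$ and has the same boundary values as $f$.

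(b) By $(*)$, the graph $J$ lies in the interior $N$ of a smooth ball $D$. Use the cell $\alpha^{-1}(D)$.

(c) Tile $\R^4$ by a lattice of cubes $q$ of side $4\delta$, and let $U_q$ be the open $\delta$-neighborhood of $q$. Assign each of the given thin sets to a cube that it meets. This writes $S$ as a finite disjoint union of thin sets $S_q\subset U_q$. Choose disjoint neighborhoods $W_q\subset U_q$ of these, and corresponding graphs $J_q\subset W_q$. Near the center of $q$ choose a smooth ball $D_q\subset q$ missing all the other $U_{q'}$.

By $(*)$ there is a diffeomorphism $\varphi_q$, supported in $U_q-\bigcup_{q'\ne q}J_{q'}$, that carries $J_q$ into $\interior D_q$. It fixes the other graphs and the other balls. Sort the cubes into $16$ classes by the parities of their coordinates, and let $\varphi$ be the composition of the $\varphi_q$, taken one class at a time. Within a class the sets $U_q$ are disjoint, so $\varphi$ moves points at most $16\cdot6\delta$. Also $\varphi(J_q)\subset\interior D_q$ for each $q$.

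By thinness, a homeomorphism $\alpha$ supported in $\bigcup W_q$ and preserving each $W_q$ carries each $S_q$ into $\varphi^{-1}(\interior D_q)$. As $\varphi\alpha$ moves points at most $102\delta$, the cells $(\varphi\alpha)^{-1}(D_q)$ have diameter at most $208\delta$.
\end{proof}

\subsection*{Cork Theorems}

We use three forms of the cork theorem. The first is from \cite{cfhs,matveyev}; see also \cite{kirby}. The other two follow from the Relative Involutory Cork Theorem and the Separation Theorem of \cite{ms}. They concern \emph{simple} corks $(P,\tau)$, about which we only need to know that $P\cup_{\id}-P$ and $P\cup_\tau-P$ are both diffeomorphic to $S^4$.

\begin{enumerate}
\item[(C1)] An h-cobordism between closed simply-connected $4$-manifolds $X$ and $X'$ is a smooth product outside a sub-h-cobordism between compact contractible submanifolds $C\subset X$ and $C'\subset X'$. These can be chosen with $C\times I\cong C'\times I\cong B^5$.
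\item[(C2)] If $C$ and $C'$ are compact and contractible, then any diffeomorphism $\partial C\to\partial C'$ extends to a diffeomorphism after $C$ is twisted along a suitable simple cork in its interior.
\item[(C3)] Given finitely many manifolds $X_k$ homeomorphic to a closed simply-connected $X$, there are disjoint simple corks $(P_k,\tau_k)$ in $X$ such that twisting $P_k$ yields $X_k$.
\end{enumerate}

The manifolds $C$ and $C'$ in (C1), and all simple corks, embed smoothly in $\R^4$ because their doubles are $S^4$. This will reduce Theorem~\ref{T:main} and the corollaries to a statement about Euclidean space.

\begin{theorem}\label{T:local}
Let $h\colon V\to V'$ be a homeomorphism between simply-connected open subsets of $\R^4$, with $\Sing(h)$ compact. Then $h$ can be modified within $V$ so that its singular set lies in a tame Cantor set $K$, where $K$ and $h(K)$ have Hausdorff dimension at most $2$.
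\end{theorem}

\section{Construction of the Cantor Set: the proof of Theorem~\ref{T:main}}

We first show that a null-homotopic $2$-complex can be re-embedded near a second $2$-complex without disturbing their intersection. Framings must be tracked as well. If $V\subset\R^4$ is open and simply-connected and $e\colon V\to V$ is an orientation-preserving smooth embedding, then its derivative $V\to\GL^+(4)$ lifts to the connected double cover of $\GL^+(4)$. We write $\widetilde{de}$ for a choice of lift.

\begin{lemma}\label{L:copy}
Let $U\subset V\subset\R^4$ be open sets, with $U$ connected and $V$ simply-connected. Let $Y$ and $Z$ be $2$-dimensional subcomplexes of two triangulations of $V$, with $Z\subset U$, and with $Y$ finite and null-homotopic in $V$. After $Y$ is moved by a compactly supported diffeomorphism, there is an orientation-preserving smooth embedding $e\colon V\to U$ such that
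\[
Y\cap e^{-1}(Z)=Y\cap Z,
\]
and such that $e=\id$ and $\widetilde{de}=1$ near this set.
\end{lemma}

\begin{proof}
Orient the simplices. Put $Y$ in general position, so that it meets $Z$ transversely in finitely many points, interior to triangles of both complexes. For any map $f\colon Y\to V$ in general position, the intersection numbers
\[
c(f)(a\times b)=f(a)\cdot b
\]
of triangles $a\subset Y$ and $b\subset Z$ define a finitely supported cellular $4$-cocycle on $Y\times Z$. It represents the pullback of the Thom class of the diagonal in $V\times V$. Since $Y$ is compact and $Z$ is closed in $V$, its class in $H^4_c(Y\times Z;\Z)$ depends only on the homotopy class of $f$. The inclusion $i$ of $Y$ is homotopic to a constant map missing $Z$. Hence $c(i)$ is a finite sum of coboundaries $\pm\delta(a\times b)^*$, where one of $a,b$ is an edge and the other a triangle, and the star denotes the dual cochain.

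Begin with an orientation-preserving embedding $e$ of $V$ in a small ball in $U-Z$, so that $c(e|_Y)=0$. We change $e$ by isotopies of $U$ that push thin fingers along arcs. The interiors of these arcs can be chosen in the connected set $U-(e(Y)\cup Z)$. If $a$ is an edge and $b$ a triangle, push a short segment of $e(a)$ once through $b$. If $a$ is a triangle and $b$ an edge, push a small disk of $e(a)$ once across $b$. In either case $c(e|_Y)$ changes by $\pm\delta(a\times b)^*$, and both signs are available. So we may arrange that $c(e|_Y)=c(i)$.

Next, add cancelling pairs of intersections with $Z$ by finger moves on $e(Y)$ and on $Y$. When $Y$ is moved by a diffeomorphism $\theta$, we replace $e$ by $e\theta^{-1}$, so that $e(Y)$ is unchanged. In this way arrange, for all triangles $a$ and $b$, that $a\cap b$ and $e(a)\cap b$ have the same number of positive points and the same number of negative points. Now slide points within the open triangles: precompose $e$ with a diffeomorphism of $V$ preserving the simplices of $Y$, and postcompose it with a diffeomorphism of $U$ preserving those of $Z$. This gives $Y\cap e^{-1}(Z)=Y\cap Z$, with $e$ fixing each point $p$ of this set, and with the two intersection signs at $p$ equal.

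Near $p$ take coordinates $(z,w)\in\R^2\times\R^2$ in which $Y=\{w=0\}$ and $Z=\{z=0\}$. Locally $e(Y)$ is a graph over the $z$-plane. After postcomposing with a diffeomorphism supported near $p$ that preserves $z$, we may assume that the germ of $e$ at $p$ preserves the $z$-plane. It preserves the orientations of this plane and of $V$. By uniqueness of disks and of tubular neighborhoods, its inverse is the germ of a diffeomorphism supported near $p$ and preserving $Y$. Precomposing with that diffeomorphism makes $e$ the identity near $p$.

Finally, choose a lift $\widetilde{de}$. Its value near each $p$ is $\pm1$. Where it is $-1$, precompose with the map that rotates $z$ through an angle depending on $|z|^2+|w|^2$, equal to $2\pi$ near $p$ and to $0$ outside a small ball. This map preserves $Y$, is the identity near $p$, and changes the sign at $p$ alone. None of these local changes affects $Y\cap e^{-1}(Z)$.
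\end{proof}

The following lemma is the main step. It isolates the singular points that lie in a closed set $E$, in a piece contained in a given neighborhood $U$ of $E$.

\begin{lemma}\label{L:fold}
Let $V\subset\R^4$ be open, and let
\[
E\subset\interior F\subset F\subset U_0\subset\overline{U_0}\subset U
\]
be subsets of $V$, with $E,F$ closed, $U_0,U$ open, and closures taken in $V$. Suppose that $V$, $V-F$ and $U_0$ are simply-connected, and that $U$ and $U_0-F$ are connected. Then any homeomorphism $h\colon V\to V'$ with compact singular set can be modified within $V$ so that
\[
\Sing(h)\subset S\cup T,
\]
where $S$ and $T$ are disjoint compact sets, $S\subset U$ is thin, and $T\subset V-E$.
\end{lemma}

\begin{proof}
\emph{Step 1. Re-embedding a neighborhood of the singular set.}
By Lemmas~\ref{L:thin} and~\ref{L:props}(b), we may assume that $\Sing(h)$ lies in a cell $B\subset V$. Take $Y$ from Lemma~\ref{L:spine}, applied to $B\subset V$, and take $Z\subset U$ from Lemma~\ref{L:engulf}. Apply Lemma~\ref{L:copy} to obtain $e\colon V\to U$. Although $Y$ has been moved, $B$ can still be carried into any neighborhood of it by a compactly supported diffeomorphism.

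Let $O$ be a relatively compact open neighborhood of $Y\cap Z$ on which $e=\id$ and $\widetilde{de}=1$. The compact set $Y-O$ and its image under $e$ both miss $Z$. So it has a compact neighborhood $A$ such that $A\cup e(A)$ misses $Z$. The set $W=O\cup\interior A$ is a neighborhood of $Y$, and we may therefore assume that $\Sing(h)\subset W$.

By the choice of $Z$, a diffeomorphism $\psi$ supported in $U$ moves $A\cup e(A)$ off $F$. Replace $h,e,A,W$ by $h\psi^{-1},\psi e\psi^{-1},\psi(A),\psi(W)$, and transport $\widetilde{de}$ using a lift of $d\psi$. We still have $\Sing(h)\subset W$ and $e(V)\subset U$. In addition,
\begin{equation}\label{E:A}
(A\cup e(A))\cap F=\varnothing,\qquad e=\id\ \text{ and }\ \widetilde{de}=1\ \text{ on }\ W-A.
\end{equation}
In particular,
\begin{equation}\label{E:fix}
\text{if $x\in W$, and either $x$ or $e(x)$ lies in $F$, then $e(x)=x$.}
\end{equation}

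\smallskip
\emph{Step 2. For every graph $J\subset W$, there is a diffeomorphism $\gamma$ supported in $V-F$ that agrees with $e$ near $J$.}
Subdivide $J$ and write it as a union of subgraphs $J_0$ and $J_1$ with no common edges, where $J_0$ misses $A$ and $J_1$ misses $F$. By \eqref{E:A}, we have $e=\id$ and $\widetilde{de}=1$ near $J_0$. By \eqref{E:fix}, $e(J_1)$ misses $F$. We build $\gamma$ by an isotopy supported in the simply-connected set $V-F-J_0$. The isotopy determines a lift $\widetilde{d\gamma}$, equal to $1$ near $J_0$.

First move small balls about the vertices of $J$ outside $J_0$, so that $\gamma=e$ on them. By adding a full rotation of a ball where necessary, arrange also that $\widetilde{d\gamma}=\widetilde{de}$ there. The images under $\gamma$ and $e$ of each edge of $J_1$ now agree near their ends, and their middle parts are homotopic rel endpoints in $V-F-J_0$. By general position, a further isotopy, fixed near the images of the vertices, makes $\gamma=e$ on all of $J$.

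The normal derivative of $\gamma^{-1}e$ along an edge is then a loop in $\GL^+(3)$. It is null-homotopic in $\GL^+(4)$ because the two lifts agree at both ends. Hence it is null-homotopic in $\GL^+(3)$. By uniqueness of tubular neighborhoods, a last isotopy supported near the middle parts of the edges makes $\gamma=e$ near $J$.

\smallskip
\emph{Step 3. Moving the singular set.}
By Lemma~\ref{L:thin}, modify $h$ within $W$ so that $\Sing(h)$ lies in a thin set $S_0\subset W$. Let $E'\subset\interior F$ be a closed neighborhood of $E$. Choose $\eps>0$ smaller than the distance from the compact set $E'\cap\overline W$ to $V-F$. Let $J\subset W$ be the graph provided by thinness for $\eps$ and $W$, and take $\gamma$ from Step~2. Then $\gamma=e$ on an open neighborhood $N$ of $J$. Choose a homeomorphism $\alpha$ supported in $W$, moving points less than $\eps$, with $\alpha(S_0)\subset N$. Let $\beta$ be the homeomorphism equal to $e\alpha e^{-1}$ on $e(W)$ and to the identity elsewhere, and set
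\[
g=\beta^{-1}\gamma\,\alpha .
\]
This is a compactly supported homeomorphism of $V$.

We claim that $g$ agrees with $e$ near $S_0$, and with the identity on $E'$. For $x$ near $S_0$ we have $\alpha(x)\in N$, and so $g(x)=\beta^{-1}e\alpha(x)=e(x)$. For $x\in E'$ we have $\alpha(x)\in F$ by the choice of $\eps$, so $\gamma$ fixes $\alpha(x)$. It remains to see that $\beta(x)=\alpha(x)$. If $x\in W$, this holds because $e$ fixes both $x$ and $\alpha(x)$, by \eqref{E:fix}. If $x\notin W$, then \eqref{E:fix} shows that $x\notin e(W)$, and so $\alpha$ and $\beta$ both fix $x$. This proves the claim.

Now put $S=e(S_0)$ and $T=\Sing(g^{-1})$. The set $S\subset U$ is thin, since $e$ is a smooth embedding. The set $T$ is compact, and by the claim it misses both $S$ and $E$. By \eqref{E:sing}, $\Sing(hg^{-1})\subset S\cup T$.
\end{proof}

Because $S$ is thin, deleting it has no effect on the connectivity hypotheses in Lemma~\ref{L:fold}. This allows the lemma to be applied repeatedly.

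\begin{proposition}\label{P:fragment}
Let $R\subset\R^4$ be an open set homeomorphic to $\R^4$, and let $h\colon R\to R'$ be a homeomorphism with compact singular set. For any $\eps>0$, one can modify $h$ within $R$ so that its singular set is covered by the interiors of finitely many disjoint cells in $R$ of diameter less than $\eps$.
\end{proposition}

\begin{proof}
Choose a homeomorphism $R\to\R^4$ taking $\Sing(h)$ into the open unit ball, and use it to define polar coordinates $(r,\omega)$ on $R$. These coordinates are only topological; the smooth structure on $R$ is unchanged. Until the last paragraph, diameters are measured in these coordinates.

Let $\eta=1/n$ for a large integer $n$. Choose a partition of unity $v_1,\dots,v_l$ on $S^3$ such that each set $\{v_j>0\}$ is a round open disk of diameter less than $\eta$. Let $u_1,\dots,u_m$ be the list $\eta v_1,\dots,\eta v_l$ repeated $n-5$ times, and put
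\[
\rho_k=1-(u_1+\dots+u_k),\qquad \Omega_k=\{r<\rho_k(\omega)\}.
\]
The star-shaped sets $\Omega_k$ decrease from the unit ball $\Omega_0$ to the ball $\Omega_m$ of radius $5\eta$. Each function $\rho_k$ varies by at most $\eta$ over $S^3$.

We show by induction that $h$ can be modified so that
\[
\Sing(h)\subset S_1\cup\dots\cup S_k\cup T_k,
\]
where the $S_i$ are disjoint thin sets of diameter less than $10\eta$, and $T_k$ is a compact subset of
\[
V_k=\Omega_k-(S_1\cup\dots\cup S_k).
\]
This is clear for $k=0$. Given the statement for some $k<m$, write $\rho=\rho_k$ and $u=u_{k+1}$, and define subsets of $V_k$ by
\[
E=\{r\ge\rho-u\},\quad F=\{r\ge\rho-2u\},\quad U_0=\{r>\rho-3u\},\quad U=\{r>\rho-4u\}.
\]
Note that $\rho-4u\ge2\eta$. On $V_k$ we have $r<\rho$, so any inequality $r\ge\rho-tu$ with $t>0$ forces $u>0$. Hence these sets are nested as in Lemma~\ref{L:fold}. Before the thin set $S_1\cup\dots\cup S_k$ is deleted, $V_k$ and $V_k-F$ are star-shaped, while $U$, $U_0$ and $U_0-F$ are each homeomorphic to the product of the disk $\{u>0\}$ with an open interval. By Lemma~\ref{L:props}(a), all five sets are simply-connected.

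Apply Lemma~\ref{L:fold} to $h|_{V_k}$, whose singular set is a closed subset of $T_k$, and call the resulting sets $S_{k+1}$ and $T_{k+1}$. The first lies in $U$, which has diameter at most $6\eta$. The second lies in $V_k-E-S_{k+1}=V_{k+1}$. This completes the induction.

By Lemma~\ref{L:thin}, the last set $T_m$ can also be replaced by a thin subset of $V_m$, and this has diameter less than $10\eta$. Lemma~\ref{L:props}(c) now covers $\Sing(h)$ by the interiors of disjoint cells of diameter at most $2080\eta$ in the maximum norm. Discard any that miss the unit ball. For large $n$ the remaining cells lie in the compact set $\{r\le2\}$, and by uniform continuity they have diameter less than $\eps$ in the original metric.
\end{proof}

\subsection*{Proof of Theorem~\ref{T:local}}

We construct successive modifications $h_n$ of $h$, and finite families $\mathcal B_n$ of disjoint cells in $V$ whose interiors cover $\Sing(h_n)$. Lemmas~\ref{L:thin} and~\ref{L:props}(b) give $h_0$, with $\mathcal B_0$ a single cell. For $n\ge1$ we require the following.
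\begin{enumerate}
\item[(i)] $h_n$ is obtained by modifying $h_{n-1}$ within the interior of each cell of $\mathcal B_{n-1}$.
\item[(ii)] The cells of $\mathcal B_n$ lie in the interiors of those of $\mathcal B_{n-1}$, with at least two in each.
\item[(iii)] For $n$ odd, the cells of $\mathcal B_n$ have diameter less than $1/n$, and their union is covered by balls whose diameters $d_i$ satisfy $\sum d_i^{\,2+1/n}<1/n$. For $n$ even, the same holds for their images under $h_n$.
\end{enumerate}

Suppose that $n$ is odd. Apply Proposition~\ref{P:fragment} to $h_{n-1}$ on the interior of each cell of $\mathcal B_{n-1}$, with $\eps=1/n$. Add small cells if necessary to satisfy (ii). The new cells have disjoint neighborhoods of diameter less than $1/n$ inside the old ones. By Lemma~\ref{L:spine}, a diffeomorphism supported in these neighborhoods moves the new cells, and the singular set with them, as close as we like to a finite $2$-complex. That complex has $(2+1/n)$-dimensional Hausdorff measure zero, so (iii) can be achieved. For $n$ even, apply the same construction to $h_{n-1}^{-1}$ on the interiors of the image cells in $V'$. Invert the result to get $h_n$, and pull the new cells back by $h_n$.

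If $B\in\mathcal B_n$ and $m\ge n$, then $h_m(B)=h_n(B)$, and $h_m=h_n$ outside the cells of $\mathcal B_n$. By (ii) and (iii), the diameters of the cells tend to zero in both $V$ and $V'$. Thus $h_n$ and $h_n^{-1}$ converge uniformly to mutually inverse homeomorphisms. The limit $h_\infty$ is a diffeomorphism off the tame Cantor set
\[
K=\bigcap_n\ \bigcup_{B\in\mathcal B_n}B.
\]
By (iii), both $K$ and $h_\infty(K)$ have Hausdorff dimension at most $2$. \qed

\subsection*{Proof of Theorem~\ref{T:main}}

Orient $X$ and $X'$ so that the given homeomorphism $h$ preserves orientation. By Wall \cite{wall} (see also \cite{kreck}), the isometry $h_*$ of intersection forms is induced by a smooth h-cobordism. Then (C1) gives a diffeomorphism $X-\interior C\to X'-\interior C'$. Extend it smoothly over collars of $\partial C$ and $\partial C'$, and then to a homeomorphism $X\to X'$ by \cite{freedman}. The singular set is compact in $\interior C$, so Theorem~\ref{T:local} applies to the restriction $\interior C\to\interior C'$.

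The resulting homeomorphism $X\to X'$ is a diffeomorphism off a Cantor set of the required kind. It induces $h_*$, since $H_2(X)$ is carried by $X-C$. Homeomorphisms of closed simply-connected $4$-manifolds that induce the same map on homology are isotopic \cite{perron,quinn-isotopy,gghkp}, and the theorem follows. \qed

\subsection*{Proofs of the Corollaries}

For Corollary~\ref{C:cork}, use (C2) and \cite{freedman} to extend the boundary map to a homeomorphism whose singular set lies in the interior of a simple cork $P$, and which takes $P$ onto a smooth copy of $P$. Then apply Theorem~\ref{T:local} to $\interior P$.

For Corollary~\ref{C:equiv}, we adapt the permutation construction of \cite{akmr}. Take disjoint simple corks $(P_g,\tau_g)$ in $X$ as in (C3), and let $(P,\tau)$ be their disjoint union. Since its double and twisted double are standard, a simple cork has an embedding in any ball whose twist does not change the ambient manifold. So there are disjoint embeddings $s_g\colon P\to X$ such that twisting $s_g(P)$ yields $X_g$: use the given embedding on $P_g$, and place the other components in small balls in this trivial way.

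By Corollary~\ref{C:cork}, $\tau$ extends to a homeomorphism of $P$ that is a diffeomorphism off a tame Cantor set $K_0$. Pulling back by it gives a second smooth structure on $P$, equal to the first off $K_0$. Let $\sigma_g$ be the smooth structure on $X$ that uses the second structure on $s_g(P)$ and the original one elsewhere. Then $(X,\sigma_g)\cong X_g$, and all the $\sigma_g$ agree off $K=\bigcup_g s_g(K_0)$. Let $G$ act on $U=\bigcup_g s_g(\interior P)$ by $g\cdot s_k(x)=s_{gk}(x)$. The element $g$ is a diffeomorphism $(U,\sigma_1)\to(U,\sigma_g)$. Therefore regluing $U$ by $g$ converts $(X,\sigma_1)\cong X$ into $(X,\sigma_g)\cong X_g$. \qed

\begin{remark*}
The group of a cork in \cite{akmr} must act on a homology sphere. No such condition arises here, because a neighborhood of a Cantor set need not be connected. Note also that the small pieces in Proposition~\ref{P:fragment} are topological cells. We do not know whether they can always be replaced by disjoint smooth, compact, contractible submanifolds of small diameter.
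\end{remark*}

\section{Sharpness}

We now prove Theorem~\ref{T:sharp}, and show that neither the isotopy nor the hypothesis on the fundamental group can be dropped from Theorem~\ref{T:main}.

\subsection*{Proof of Theorem~\ref{T:sharp}}

Choose vector fields $\xi_1,\dots,\xi_N$ spanning every tangent space of $X$, and let $\Phi_t$ be the time-one flow of $\sum t_i\xi_i$. On a small ball $D\subset\R^N$ about the origin, the map $t\mapsto\Phi_t(x)$ is a submersion for each $x$. Triangulate $X$. For each triangle $a$, the set
\[
\{(x,t)\in a\times D:\ \Phi_t(x)\in\Sing(h)\}
\]
lies locally, in suitable smooth coordinates, in $\Sing(h)\times\R^{N-2}$. It therefore has $N$-dimensional Hausdorff measure zero, and so does its projection to $D$. Hence for almost every $t$, the image of the $2$-skeleton under $\Phi_t$ misses $\Sing(h)$.

By Lemma~\ref{L:squeeze} and $(*)$, it follows that $\Sing(h)$ lies in the interior of a smooth ball $B$. Then $h(B)$ is a smooth contractible submanifold bounded by $S^3$, and $h$ is a diffeomorphism outside $\interior B$. Thus $X'\cong X\cs\Sigma$, where $\Sigma$ is obtained by capping off $h(B)$. \qed

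\begin{remark*}
Take $X=K3\cs\cpbar$ and $X'=3\cp\cs20\cpbar$, the pair related by Akbulut's cork. Every $X\cs\Sigma$ has a nonzero Seiberg--Witten invariant \cite{kmt}, and $X'$ has none. So for this pair the set $K$ in Theorem~\ref{T:main} has Hausdorff dimension exactly $2$. It is covered by the interiors of arbitrarily small disjoint topological balls, but not by those of any family of disjoint smooth balls in $X$.
\end{remark*}

\begin{proposition}\label{P:approx}
There is a homeomorphism of $\cp$ that is not a uniform limit of homeomorphisms with totally disconnected singular sets.
\end{proposition}

\begin{proof}
We use the Casson--Freedman construction of a large exotic $\R^4$; see \cite[\S9.4]{gs}. It gives a collared topological submanifold $N$ of $M=\cp\cs9\cpbar$, homeomorphic to the complement of an open ball in $\cp$, and a smooth embedding $j$ of a neighborhood of $N$ in $\cp$. The intersection form of $M-\interior N$ is the negative definite form $-E_8\oplus\langle-1\rangle$, and $Q=\cp-j(\interior N)$ is a cell.

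Fix a smooth ball $D\subset\cp$. The homeomorphisms $f$ with $f(Q)\subset\interior D$ form a nonempty open set. Suppose that one of them has totally disconnected singular set. Then some relatively open and closed subset of $\Sing(f)$ contains $\Sing(f)\cap Q$ and lies in $f^{-1}(\interior D)$. A small smooth compact neighborhood $W$ of its union with $Q$ satisfies
\[
Q\subset\interior W,\qquad f(W)\subset\interior D,\qquad \partial W\cap\Sing(f)=\varnothing.
\]
View $D$ as a subset of $S^4$. Remove $j^{-1}(\cp-W)$ from $M$, and glue in $S^4-f(\interior W)$ by the map $fj$, which is a diffeomorphism near the boundary. The result is a smooth closed manifold homeomorphic to
\[
(M-\interior N)\cup(S^4-f(\interior Q)).
\]
The second piece is a ball by the topological Schoenflies theorem. So this manifold is simply-connected with form $-E_8\oplus\langle-1\rangle$, contradicting Donaldson's theorem \cite{donaldson}.
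\end{proof}

\begin{remark*}
A homeomorphism $X\to X'$ has a Kirby--Siebenmann obstruction to smoothing in $H^3(X;\Z_2)$, which vanishes on any open set where the map is a diffeomorphism. For a Cantor set $K$, duality shows that $H^3(X;\Z_2)\to H^3(X-K;\Z_2)$ is injective. So the conclusion of Theorem~\ref{T:main} forces the obstruction to vanish. It therefore fails for $\R P^4$ and the exotic copies of Cappell and Shaneson \cite{cs}. For general fundamental groups, the dimension one given by Quinn's theory cannot be lowered.
\end{remark*}

\begin{thebibliography}{99}

\bibitem{akbulut} S.~Akbulut, \emph{A fake compact contractible $4$-manifold}, J. Differential Geom. \textbf{33} (1991), 335--356.

\bibitem{akmr} D.~Auckly, H.~J.~Kim, P.~Melvin and D.~Ruberman, \emph{Equivariant corks}, Algebr. Geom. Topol. \textbf{17} (2017), 1771--1783.

\bibitem{cs} S.~Cappell and J.~Shaneson, \emph{Some new four-manifolds}, Ann. of Math. \textbf{104} (1976), 61--72.

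\bibitem{cfhs} C.~Curtis, M.~Freedman, W.-C.~Hsiang and R.~Stong, \emph{A decomposition theorem for h-cobordant smooth simply-connected compact $4$-manifolds}, Invent. Math. \textbf{123} (1996), 343--348.

\bibitem{df} S.~DeMichelis and M.~Freedman, \emph{Uncountably many exotic $\R^4$'s in standard $4$-space}, J. Differential Geom. \textbf{35} (1992), 219--254.

\bibitem{donaldson} S.~Donaldson, \emph{An application of gauge theory to four-dimensional topology}, J. Differential Geom. \textbf{18} (1983), 279--315.

\bibitem{freedman} M.~Freedman, \emph{The topology of four-dimensional manifolds}, J. Differential Geom. \textbf{17} (1982), 357--453.

\bibitem{fq} M.~Freedman and F.~Quinn, \emph{Topology of $4$-manifolds}, Princeton Math. Series 39, Princeton Univ. Press, 1990.

\bibitem{gghkp} D.~Gabai, D.~Gay, D.~Hartman, V.~Krushkal and M.~Powell, \emph{Pseudo-isotopies of simply connected $4$-manifolds}, arXiv:2311.11196.

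\bibitem{gompf} R.~Gompf, \emph{Infinite order corks}, Geom. Topol. \textbf{21} (2017), 2475--2484.

\bibitem{gs} R.~Gompf and A.~Stipsicz, \emph{$4$-manifolds and Kirby calculus}, Grad. Stud. Math. 20, Amer. Math. Soc., 1999.

\bibitem{kirby} R.~Kirby, \emph{Akbulut's corks and h-cobordisms of smooth, simply connected $4$-manifolds}, Turkish J. Math. \textbf{20} (1996), 85--93.

\bibitem{kmt} D.~Kotschick, J.~Morgan and C.~Taubes, \emph{Four-manifolds without symplectic structures but with nontrivial Seiberg--Witten invariants}, Math. Res. Lett. \textbf{2} (1995), 119--124.

\bibitem{kreck} M.~Kreck, \emph{h-cobordisms between $1$-connected $4$-manifolds}, Geom. Topol. \textbf{5} (2001), 1--6.

\bibitem{matveyev} R.~Matveyev, \emph{A decomposition of smooth simply-connected h-cobordant $4$-manifolds}, J. Differential Geom. \textbf{44} (1996), 571--582.

\bibitem{ms} P.~Melvin and H.~Schwartz, \emph{Higher order corks}, Invent. Math. \textbf{224} (2021), 291--313.

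\bibitem{perron} B.~Perron, \emph{Pseudo-isotopies et isotopies en dimension quatre dans la cat\'egorie topologique}, Topology \textbf{25} (1986), 381--397.

\bibitem{quinn} F.~Quinn, \emph{Ends of maps. III: Dimensions $4$ and $5$}, J. Differential Geom. \textbf{17} (1982), 503--521.

\bibitem{quinn-isotopy} F.~Quinn, \emph{Isotopy of $4$-manifolds}, J. Differential Geom. \textbf{24} (1986), 343--372.

\bibitem{stallings} J.~Stallings, \emph{The piecewise-linear structure of Euclidean space}, Proc. Cambridge Philos. Soc. \textbf{58} (1962), 481--488.

\bibitem{wall} C.~T.~C.~Wall, \emph{On simply-connected $4$-manifolds}, J. London Math. Soc. \textbf{39} (1964), 141--149.

\end{thebibliography}

\end{document}
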